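\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{claim}{Claim}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\newcommand{\ee}{\varepsilon}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\hh}{\mathcal{H}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{A polynomial dichotomy for Euclidean sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a class of metric spaces either contains every finite subset of Hilbert space almost isometrically, or distorts some $n$-point subsets of Hilbert space by a power of $n$. This settles the Hilbert space case of a question of Mendel \cite{Mendel}. We deduce it from a dichotomy in each dimension $k$: if the class does not contain a $k$-dimensional normed space, then it satisfies a discrete Besicovitch inequality with a power saving.
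\end{abstract}

\maketitle

\section{Introduction}

In $1992$, J. Matou\v{s}ek \cite{Matousek} proved that a metric space which contains all finite subsets of $L_p$ with uniformly bounded distortion contains all of them with distortion arbitrarily close to $1$. Arora et al.\ \cite{ALNRRV} asked for quantitative forms of such dichotomies, in which the distortion, once it exceeds $1$, is forced to grow at a definite rate with the number $n$ of points (see \cite{Mendel} for a survey). For subsets of the line the rate is a power of $n$ \cite{Matousek, Mendel}. Bourgain, Milman, and Wolfson \cite{BMW} obtained a power of $\log n$ for subsets of $L_1$, and Mendel and Naor \cite{MNcotype} obtained a power of $\log n$ for arbitrary finite metric spaces. For trees there is no dichotomy at all \cite{MNtrees}. Mendel \cite[Question 4]{Mendel} asked whether there is a substantial quantitative dichotomy for the finite subsets of $L_p$, and in particular of $L_2$. The purpose of this paper is to answer the question for $L_2$. The rate turns out to be a power of $n$, as it is for the line. This is the best possible form of the answer, and it fails for every Banach space which is not isomorphic to a Hilbert space.

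The \emph{distortion} of an injective map $f$ between metric spaces is $\Lip(f)\Lip(f^{-1})$, and it is $1$ if the domain is a point. Throughout, $\hh$ is a non-empty class of metric spaces, which may consist of a single space. For a finite metric space $S$, we write $c_\hh(S)\in[1,\infty]$ for the infimum of the distortions of the embeddings of $S$ into members of $\hh$, and we put
$$D_n(\hh)=\sup\{c_\hh(S): S\subset \ell_2 \text{ has at most } n \text{ points}\}.$$

\begin{mainthm}\label{A}
For every class $\hh$, either $D_n(\hh)=1$ for all $n$, or there exists $\beta>0$ such that $D_n(\hh)\geqslant n^\beta$ for all sufficiently large $n$.
\end{mainthm}

The sets which witness the second alternative are grids of a fixed dimension. Fix $k\in\nn$, and let $|\cdot|$ denote the $\ell_\infty$ norm on $\rr^k$. Unless we say otherwise, subsets of $\rr^k$ carry this norm. Let $G_m=\{0,\ldots,m\}^k$. A \emph{cell} is one of the $m^k$ unit cubes with vertices in $G_m$, and $\mathbb{E}$ denotes the average over all cells. Given $f:G_m\to (H,d_H)$ and a cell $Q$, let
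$$\ell_f(Q)=\diam f(Q\cap G_m),\qquad w(f)=\min_{1\leqslant i\leqslant k}\min\{d_H(f(x),f(y)): x,y\in G_m,\ x_i=0,\ y_i=m\}.$$
Thus $w(f)$ is the least distance between the images of two opposite faces.

Let $a_m(\hh)$ be the least $a\geqslant 0$ such that every map $f$ from $G_m$ to a member of $\hh$ satisfies
$$w(f)\leqslant a\, m\Lip(f).$$
For $1\leqslant p<\infty$, let $b_{p,m}(\hh)$ be the least $b\geqslant 0$ such that every such map satisfies
$$w(f)\leqslant b\, m\,(\mathbb{E}\ell_f^p)^{1/p}.$$
These constants play for grids the role that the type and subtype constants of \cite{BMW} and \cite{Causey} play for Hamming cubes. We have
\begin{equation}\label{chain}
1/c_\hh(G_m)\leqslant a_m(\hh)\leqslant b_{p,m}(\hh)\leqslant 1.
\end{equation}
Indeed, $w(f)\geqslant m/\Lip(f^{-1})$ if $f$ is injective, $\ell_f\leqslant \Lip(f)$, and $w(f)$ is at most the sum of $\ell_f$ over any column of $m$ cells. The last inequality in \eqref{chain} is a discrete relative of Besicovitch's inequality \cite{Besicovitch}, which bounds the distances between opposite faces of a Riemannian cube in terms of its volume.

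Let us say that $\hh$ \emph{contains a $k$-flat} if there is a norm $N$ on $\rr^k$ such that $c_\hh(S)=1$ for every finite subset $S$ of $(\rr^k,N)$. Our main result is the following.

\begin{mainthm}\label{B}
Let $k\in\nn$ and $k<p<\infty$. For every class $\hh$, the following are equivalent:
\begin{enumerate}[(i)]
\item $\hh$ contains a $k$-flat.
\item $c_\hh(G_m)\leqslant k$ for all $m\in\nn$.
\item $\limsup_m a_m(\hh)>0$.
\item $\limsup_m b_{p,m}(\hh)>0$.
\item For each $\beta>0$, $\sup_m m^\beta b_{p,m}(\hh)=\infty$.
\end{enumerate}
\end{mainthm}

By Auerbach's lemma, a $k$-dimensional normed space is within Banach--Mazur distance $k$ of $\ell_\infty^k$, which gives $(i)\Rightarrow(ii)$. The implications $(ii)\Rightarrow(iii)\Rightarrow(iv)\Rightarrow(v)$ follow from \eqref{chain}. The content of the theorem is therefore $(v)\Rightarrow(i)$. It says that if $\hh$ contains no $k$-flat, then there are $K,\beta>0$ such that
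\begin{equation}\label{saving}
1/c_\hh(G_m)\leqslant a_m(\hh)\leqslant b_{p,m}(\hh)\leqslant Km^{-\beta}\qquad (m\in\nn).
\end{equation}

Section $2$ compares this with earlier work and explains why the argument for $k=1$ does not extend. Section $3$ contains three lemmas, which are combined in Section $4$ to prove $(v)\Rightarrow(i)$. In Section $5$ we deduce Theorem \ref{A}, show that it is sharp, and give two further consequences. Our proof uses compactness, and it does not produce an explicit value of $\beta$.

\section{Lines versus flats; Power savings}

We begin with the two results on which the qualitative dichotomy rests.

\begin{theorem}[Kirchheim {\cite[Theorem 2]{Kirchheim}}]\label{Kir}
If $Y$ is a Banach space and $q:\rr^k\to Y$ is Lipschitz, then for almost every $y\in\rr^k$ there is a seminorm $N$ on $\rr^k$ such that
$$\|q(y')-q(y'')\|=N(y'-y'')+o(|y'-y|+|y''-y|)\qquad\text{as } y',y''\to y.$$
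\end{theorem}

\begin{theorem}[Dvoretzky \cite{Dvoretzky}]\label{Dvo}
For each $l\in\nn$ and $\ee>0$ there is $k\in\nn$ such that every $k$-dimensional normed space has a subspace which is $(1+\ee)$-isomorphic to $\ell_2^l$.
\end{theorem}

If the grids $G_m$ embed into $\hh$ with bounded distortion, then a limit of the embeddings is a bi-Lipschitz map on $\rr^k$, and Theorem \ref{Kir} provides a $k$-flat. Together with Theorem \ref{Dvo}, this is Matou\v{s}ek's argument as presented in \cite{Mendel}. When the distortion $D$ is allowed to grow with $m$, one can use the quantitative form of Theorem \ref{Kir} due to Azzam and Schul \cite{AS}. There the error is measured against the Lipschitz constant, so the approximating seminorm is known to be a norm only if the relative error $\delta$ is below $1/D$. Since a Lipschitz function can stay $\delta$-far from affine functions for about $\delta^{-2}$ dyadic generations, this route cannot be expected to give more than a power of $\log m$.

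For $k=1$ the power saving is known, and it has a short proof. The sequence $a_m(\hh)$ is then submultiplicative, so it either equals $1$ identically or decays like a power of $m$; see \cite[Section 3]{Mendel}, and \cite{TW} for the related characterization of snowflakes. In geometric terms, one passes to a subinterval on which the stretch of $f$ is nearly as large as on all smaller intervals, and there $f$ is nearly a geodesic. For $k\geqslant 2$ this procedure still finds only a line. Consider the metric $|x-y|+D|h(x)-h(y)|$, where $h:\rr^k\to\rr$ is $1$-Lipschitz. Where the stretch is largest, a cube is mapped to a long thin set, and the remaining $k-1$ directions are invisible. Nor is there an evident submultiplicativity, since knowing that each small cube has two close opposite faces gives no bound for its diameter.

In higher dimensions, the closest earlier results concern the asymptotic rank. Wenger \cite{WengerRank} showed that in quasiconvex complete spaces with cone type inequalities, the absence of flats in asymptotic cones improves the Euclidean isoperimetric inequality by a factor tending to zero. Peteranderl \cite{Peteranderl} strengthened this to a linear inequality for Hadamard spaces of finite asymptotic Nagata dimension. Theorem \ref{B} assumes no contractibility, curvature bound, or finiteness of dimension.

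We replace the stretch by a normalized Jacobian integral
$$\frac{\bigl|\int g\det\nabla u\bigr|}{(\diam\{g\neq 0\})^{1/2-\eta}\ V(g\neq 0)^{1+1/(2k)}},$$
where $g$ and $u$ are $1$-Lipschitz for the metric pulled back by $f$, $V$ is a weighted volume, and $\eta>0$ is small. As in \cite{BMW} and \cite{Causey}, we choose an almost extremal configuration, so that all of its parts obey a matching upper bound. The parameter $\eta$ forces the extremal pair to live at a large scale. The exponent of $V$ exceeds $1$, so many light pieces contribute little, and this takes the place of a doubling condition. It follows that the slices of the extremal pair by $u$ are nearly atomic measures. The last step, from a Lipschitz family of atomic slices to a rectifiable set, is the slicing argument of Ambrosio and Kirchheim \cite{AK}, which has its origins in the work of Jerrard and Soner \cite{JS} and White \cite{White}. Rectifiability under a concave power of the mass appears in \cite{White}, and Jacobian estimates with fractional exponents were studied by Z\"ust \cite{Zust}. Our functionals have no uniform mass bound, so we prove what we need directly and do not use the theory of currents.

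The restriction $p>k$ in Theorem \ref{B} is necessary. Let $\hh$ consist of the unit sphere of $\ell_\infty^k$. A subset of this sphere of diameter $R$ has $O((R/r)^{k-1})$ points which are $r$-separated, for $r\leqslant R$, so $\hh$ contains no $k$-flat. For odd $m$, let $o$ be the center of $[0,m]^k$ and let $f(x)=(x-o)/|x-o|$. Then $w(f)=2$, while $\ell_f(Q)=O(1/(1+r))$ for a cell $Q$ at distance $r$ from $o$. Hence $\mathbb{E}\ell_f^k=O(m^{-k}\log m)$, and $(v)$ holds with $p=k$.

\section{Extremal pairs and atomic families}

From now on $k<p<\infty$ are fixed and
$$\kappa=\frac{1}{2k}.$$
The letters $C$ and $c$ denote positive constants which depend only on $k$ and $p$ and may change from line to line. Lebesgue measure is denoted by $\vol$.

We use the following standard facts about Lipschitz maps on a cube $P\subset\rr^k$ of side $r$; see \cite{EG} and \cite[Chapter 5]{FG}. First, $\nabla h=0$ almost everywhere on $\{h=0\}$. Second, Morrey's inequality
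\begin{equation}\label{morrey}
\max_P h-\min_P h\leqslant Cr^{1-k/p}\|\nabla h\|_{L_p(P)}
\end{equation}
holds. Third, if $v:P\to\rr^k$ is Lipschitz and $\chi:\rr^k\to\rr$ is continuous, then
\begin{equation}\label{degree}
\int_P(\chi\circ v)\det\nabla v=\int_{\rr^k}\chi(z)\deg(v,P,z)\,dz.
\end{equation}
If one coordinate of $v$ vanishes on $\partial P$, then $v(\partial P)$ lies in a hyperplane, so the degree vanishes almost everywhere and $\int_P\det\nabla v=0$.

We will equip a cube $\Omega$ with a pseudometric $\varrho$ which is bounded by a multiple of $|x-y|$. In that setting, Lipschitz constants, diameters, and closed balls $B(x,r)$ refer to $\varrho$, while topological notions and gradients are the Euclidean ones. A function which is Lipschitz for $\varrho$ is also Lipschitz in the usual sense.

\begin{lemma}\label{extremal}
Assume $(v)$, and let $0<\eta\leqslant 1/4$ and $\tau>0$. Then there exist a cube $\Omega$ with a pseudometric $\varrho$ as above, $1$-Lipschitz maps $g:\Omega\to[-1,1]$ and $u:\Omega\to\rr^k$, a probability measure $\mu$ on $U=\{g\neq 0\}$, and $\lambda\in\rr$ such that, with
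$$T(h,v)=\lambda\int_\Omega h\det\nabla v,$$
the following hold.
\begin{enumerate}[(a)]
\item $g=0$ on $\partial\Omega$, $\diam U=1$, $|u|\leqslant 1$ on $U$, and $T(g,u)=1$. The measure $\mu$ has a density on $U$ which lies between two positive numbers.
\item If $h:\Omega\to\rr$ is Lipschitz and vanishes off $U$, and $v:\Omega\to\rr^k$ is $1$-Lipschitz, then
$$|T(h,v)|\leqslant 2\Lip(h)\,(\diam\{h\neq 0\})^{1/2-\eta}\,\mu(h\neq 0)^{1+\kappa}.$$
\item There are $H\in\hh$, $\sigma>0$, and $\pi:\Omega\to H$ such that $|\varrho(x,y)-\sigma d_H(\pi(x),\pi(y))|\leqslant\tau$ for all $x,y\in\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\beta>0$ such that
\begin{equation}\label{beta}
\beta(k+1)/\eta<1-k/p.
\end{equation}
By $(v)$, there are arbitrarily large $m$ for which some $H\in\hh$ and $f:G_m\to H$ satisfy $w(f)>m^{1-\beta}(\mathbb{E}\ell_f^p)^{1/p}$. Such a map is not constant. After multiplying $d_H$ by a constant, which is absorbed by $\sigma$, we may assume that $\mathbb{E}\ell_f^p=1$. In particular, $\ell_f\leqslant m^{k/p}$.

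Let $\Omega=[0,m]^k$. Regard $f(G_m)$ as a subset of $\ell_\infty$, and extend $f$ to the map $F:\Omega\to\ell_\infty$ which is affine in each variable separately on each cell. Put $\varrho_0(x,y)=\|F(x)-F(y)\|$. On a cell $Q$ we have $\|\partial_iF\|\leqslant\ell_f(Q)$, and $F(Q)$ lies in the convex hull of the images of the vertices. Hence each cell has $\varrho_0$-diameter at most $m^{k/p}$, and a function $h$ which is $1$-Lipschitz for $\varrho_0$ satisfies $|\partial_ih|\leqslant\ell_f(Q)$ almost everywhere on $Q$. By \eqref{morrey}, the $\varrho_0$-diameter of $\Omega$ is at most $Cm$. Let $V$ be the measure on $\Omega$ with density $1+\ell_f(Q)^p$ on each cell $Q$, so that $V(\Omega)=2m^k$.

Call a pair $(h,v)$ \emph{admissible} if $h:\Omega\to\rr$ and $v:\Omega\to\rr^k$ are $1$-Lipschitz for $\varrho_0$, $h$ vanishes on $\partial\Omega$, and $h$ is not identically zero. For such a pair, let $\Delta(h)$ be the $\varrho_0$-diameter of $\{h\neq 0\}$, and let
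$$J(h,v)=\int_\Omega h\det\nabla v,\qquad R(h,v)=\frac{|J(h,v)|}{\Delta(h)^{1/2-\eta}\,V(h\neq 0)^{1+\kappa}}.$$

Step $1$: Every admissible pair satisfies $R(h,v)\leqslant C\Delta(h)^\eta$.

The closure of $\{h\neq 0\}$ contains a zero of $h$, so $\|h\|_\infty\leqslant\Delta(h)$. Extend $h$ by zero to $\rr^k$. Every cube of Lebesgue measure $2V(h\neq 0)$ contains a zero of $h$, and $\|\nabla h\|_p\leqslant CV(h\neq0)^{1/p}$. Therefore \eqref{morrey} gives $\|h\|_\infty\leqslant CV(h\neq 0)^{1/k}$. On a cell $Q$ we have $|\det\nabla v|\leqslant k!\,\ell_f(Q)^k\leqslant k!\,(1+\ell_f(Q)^p)$. Taking the geometric mean of the two bounds for $\|h\|_\infty$, we obtain
$$|J(h,v)|\leqslant k!\,\|h\|_\infty V(h\neq 0)\leqslant C\Delta(h)^{1/2}V(h\neq 0)^{1+\kappa}.$$
This completes Step $1$. In particular, the supremum $\Theta$ of $R$ over all admissible pairs is finite.

Step $2$: If $m$ is large, then $\Theta\geqslant cm^{\eta-\beta(k+1)}$.

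Let $L=m^{1-\beta}/2$, and let $v_i(x)$ be the $\varrho_0$-distance from $x$ to the face $\{x_i=0\}$ of $\Omega$. Each point of a face is within $\varrho_0$-distance $m^{k/p}$ of a grid point of the same face. Since $\beta<1-k/p$, for large $m$ we have $v_i\geqslant w(f)-2m^{k/p}\geqslant L$ on the face $\{x_i=m\}$. Thus the linear homotopy from $v=(v_1,\ldots,v_k)$ to $x\mapsto Lx/m$ maps no point of $\partial\Omega$ into $(0,L)^k$, and $v$ has degree $1$ at every point of $(0,L)^k$. Let $\chi(z)$ be the distance from $z$ to $\rr^k\setminus(0,L)^k$, and let $h=\chi\circ v$. By \eqref{degree},
$$J(h,v)=\int_{\rr^k}\chi\geqslant cL^{k+1}.$$
The pair $(h,v)$ is admissible, $\Delta(h)\leqslant Cm$, and $V(h\neq 0)^{1+\kappa}\leqslant Cm^{k+1/2}$. This completes Step $2$.

Step $3$: Normalization.

Choose an admissible pair $(g_1,u_1)$ with $R(g_1,u_1)\geqslant\Theta/2$, and let $s=\Delta(g_1)$. Steps $1$ and $2$ give $s^\eta\geqslant cm^{\eta-\beta(k+1)}$. By \eqref{beta}, we may take $m$ so large that $2m^{k/p}/s\leqslant\tau$. Let $U=\{g_1\neq 0\}$, fix $x_0\in U$, and set
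$$\varrho=\frac{\varrho_0}{s},\qquad g=\frac{g_1}{s},\qquad u=\frac{u_1-u_1(x_0)}{s},\qquad \mu=\frac{V|_U}{V(U)},\qquad\lambda=\frac{s^{k+1}}{J(g_1,u_1)}.$$
Then $(a)$ holds. For $(b)$ we may assume $\Lip(h)=1$. Then $(sh,sv)$ is admissible, $T(h,v)=J(sh,sv)/J(g_1,u_1)$, and $(b)$ is the inequality $R(sh,sv)\leqslant 2R(g_1,u_1)$. For $(c)$, take $\sigma=1/s$ and let $\pi(x)$ be the image under $f$ of a vertex of a cell containing $x$.
\end{proof}

The next lemma splits a set into pieces of small diameter whose contributions to $T$ are summable at a fixed rate. The selection of balls, largest first, follows the decompositions used by Gromov \cite{Gromov} and Wenger \cite{WengerIso} to prove isoperimetric inequalities.

\begin{lemma}\label{pieces}
Let the data be as in Lemma \ref{extremal}. Suppose that $W\subset U$ is open and non-empty, $0<t\leqslant 1$, and $\mu(W)\leqslant\theta t^k$. Then there exist points $x_j\in W$ and Lipschitz functions $\chi_j:\Omega\to[0,1]$, $j\in\nn$, such that $\chi_j$ vanishes off $B(x_j,2t)$, and the following holds. If $h$ vanishes off $W$, $|h|\leqslant 1$, $\Lip(h)\leqslant 1/t$, and $v:\Omega\to\rr^k$ is $1$-Lipschitz, then
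$$T(h,v)=\sum_{j=1}^\infty T(h\chi_j,v)\qquad\text{and}\qquad |T(h\chi_j,v)|\leqslant Ct^{k-\eta}\theta^{1+\kappa}j^{-1-\kappa/2}.$$
In particular, $|T(h,v)|\leqslant Ct^{k-\eta}\theta^{1+\kappa}$.
\end{lemma}

\begin{proof}
Let $A=\theta t^k$. Given a Borel set $W'\subset W$, call $\ee\in\{1,1/2,1/4,\ldots\}$ \emph{heavy} for $W'$ if there is $x\in W'$ with
$$\mu(W'\cap B(x,\ee t))\geqslant A\ee^{4k}.$$
If $\mu(W')>0$, then some $\ee$ is heavy. Indeed, $B(x,r)$ contains the points of $\Omega$ in a Euclidean ball about $x$ of radius proportional to $r$, so $\liminf_{r\to0}r^{-k}\mu(W'\cap B(x,r))>0$ at every Lebesgue density point $x\in W'$.

Let $W_1=W$. If $\mu(W_j)>0$, let $\ee_j$ be the largest number which is heavy for $W_j$, let $x_j\in W_j$ be a corresponding center, and put $r_j=\ee_jt$ and $W_{j+1}=W_j\setminus B(x_j,r_j)$. If $\mu(W_j)=0$, we stop, and we put $\chi_i=0$ and $x_i=x_1$ for $i\geqslant j$. Since the sets $W_j$ decrease, the numbers $\ee_j$ do not increase. Since the sets $W_j\cap B(x_j,r_j)$ are disjoint, $\sum_j\ee_j^{4k}\leqslant1$. Therefore
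\begin{equation}\label{radii}
\ee_j^{4k}\leqslant 1/j.
\end{equation}
The balls $B(x_j,r_j)$ cover almost all of $W$. Otherwise the process does not stop, and a number which is heavy for $\bigcap_jW_j$ is heavy for every $W_j$, contrary to \eqref{radii}. We also have
\begin{equation}\label{double}
\mu(W_j\cap B(x_j,2r_j))\leqslant A(2\ee_j)^{4k}.
\end{equation}
This follows from the maximality of $\ee_j$ if $\ee_j<1$, and from $\mu(W)\leqslant A$ if $\ee_j=1$.

Let
$$e_j=\min\{1,(2-\varrho(\cdot,x_j)/r_j)_+\},\qquad S_0=0,\qquad S_j=\max_{i\leqslant j}e_i,\qquad\chi_j=S_j-S_{j-1}.$$
The radii do not increase, so $\Lip(\chi_j)\leqslant 2/r_j$. The function $\chi_j$ vanishes off $B(x_j,2r_j)$ and on $B(x_i,r_i)$ for $i<j$. The partial sums of $\sum_j\chi_j$ lie in $[0,1]$ and converge to $1$ almost everywhere on $W$, so the identity in the lemma follows by dominated convergence.

Finally, $\Lip(h\chi_j)\leqslant 3/r_j$ and $\{h\chi_j\neq0\}\subset W_j\cap B(x_j,2r_j)$. Using Lemma \ref{extremal}$(b)$, \eqref{double}, and $k\kappa=1/2$, we obtain
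$$|T(h\chi_j,v)|\leqslant\frac{6}{r_j}(4r_j)^{1/2-\eta}\bigl(A(2\ee_j)^{4k}\bigr)^{1+\kappa}\leqslant Ct^{k-\eta}\theta^{1+\kappa}\ee_j^{4k+3/2-\eta}.$$
By \eqref{radii}, $\ee_j^{4k+3/2-\eta}\leqslant\ee_j^{4k+1}\leqslant j^{-1-\kappa/2}$.
\end{proof}

The last lemma is a version of the rectifiability criterion in \cite[Section 7]{AK}. We include the proof because we assume neither separability nor measurability. For a point $q$ of a metric space $(X,d)$ and $0<r\leqslant1$, let $\phi_{q,r}=(r-d(\cdot,q))_+$.

\begin{lemma}\label{atoms}
Let $X$ be a complete metric space, let $u:X\to\rr^k$ be $1$-Lipschitz, and let $E\subset\rr^k$ have positive measure. Suppose that for each $y\in E$, $z_y$ is a non-zero finite signed measure concentrated on a countable subset of $u^{-1}(y)$. Suppose also that for some $L<\infty$,
\begin{equation}\label{tent}
|z_y(\phi_{q,r})-z_{y'}(\phi_{q,r})|\leqslant L|y-y'|\qquad(y,y'\in E,\ q\in X,\ 0<r\leqslant1).
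\end{equation}
Then $\{X\}$ contains a $k$-flat.
\end{lemma}

\begin{proof}
For each $y\in E$ choose an atom $q(y)$ of $z_y$. Then choose rational numbers $\gamma(y),r(y)\in(0,1]$ such that
$$|z_y(\{q(y)\})|\geqslant\gamma(y)\qquad\text{and}\qquad|z_y|\bigl(B(q(y),2r(y))\setminus\{q(y)\}\bigr)\leqslant\gamma(y)/4.$$
It follows that
\begin{equation}\label{peak}
|z_y(\phi_{q(y),r})|\geqslant 3\gamma(y)r/4\qquad(0<r\leqslant r(y)).
\end{equation}

Let $E_0$ be a countable dense subset of $E$, and let $X_0$ be the closure of the set of all atoms of the measures $z_y$, $y\in E_0$. Then $X_0$ is separable, and it contains every $q(y)$. Indeed, if $q(y)\notin X_0$, then $\phi_{q(y),r}$ vanishes on $X_0$ for small $r$. Then \eqref{tent} and the density of $E_0$ give $z_y(\phi_{q(y),r})=0$, contrary to \eqref{peak}.

By countable subadditivity, there are $\gamma_0,r_0$ and a set $E'\subset E$ of positive outer measure such that $\gamma(y)=\gamma_0$ and $r(y)=r_0$ on $E'$, and $\diam q(E')\leqslant r_0$. Let $y,y'\in E'$ be distinct, and let $r=d(q(y),q(y'))$. Since $u$ is $1$-Lipschitz, $r\geqslant|y-y'|$. The function $\phi_{q(y),r}$ vanishes at $q(y')$ and off $B(q(y'),2r_0)$, so $|z_{y'}(\phi_{q(y),r})|\leqslant\gamma_0r/4$. Comparing this with \eqref{peak} and \eqref{tent}, we get
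$$|y-y'|\leqslant d(q(y),q(y'))\leqslant\frac{2L}{\gamma_0}|y-y'|.$$
Since $X$ is complete, $q|_{E'}$ extends to a map $\bar q$ on the closure $P$ of $E'$ which satisfies the same inequalities.

Embed the separable space $\bar q(P)$ isometrically in $\ell_\infty$, and extend $\bar q$ coordinatewise to a Lipschitz map on $\rr^k$. Since $\vol(P)>0$, there is a density point $y\in P$ at which the conclusion of Theorem \ref{Kir} holds, with a seminorm $N$. For each $v\in\rr^k$ and $\ee>0$, choose $y_\ee(v)\in P$ such that $y_\ee(v)=y+\ee v+o(\ee)$ as $\ee\to0$. Then
$$\lim_{\ee\to0}\ee^{-1}d\bigl(\bar q(y_\ee(v)),\bar q(y_\ee(v'))\bigr)=N(v-v')\qquad(v,v'\in\rr^k).$$
The limit is at least $|v-v'|$, so $N$ is a norm. The same formula shows that every finite subset of $(\rr^k,N)$ embeds into $X$ with distortion arbitrarily close to $1$.
\end{proof}

\section{Proof of $(v)\Rightarrow(i)$}

Assume $(v)$. Fix a small $0<\eta\leqslant1/4$ and let $\tau=2^{-1/\eta}$, so that
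$$t^{-\eta}\leqslant2\qquad(\tau\leqslant t\leqslant1).$$
Let $\Omega,\varrho,g,u,U,\mu,T$ be given by Lemma \ref{extremal}. None of the constants in this section depends on $\eta$.

We first move $g$ away from the edge of $U$. For $0<\delta\leqslant1$, let $g^\delta=\max\{-\delta,\min\{\delta,g\}\}$. Apply Lemma \ref{pieces} with $W=U$, $t=\delta$, $\theta=\delta^{-k}$, and $h=g^\delta/\delta$. This gives $|T(g^\delta,u)|\leqslant C\delta^{1/2-\eta}\leqslant C\delta^{1/4}$. Fix a constant $\delta$ for which the last bound is at most $1/2$, and put
$$g_0=g-g^\delta,\qquad\xi=|g^\delta|/\delta.$$
Then $g_0$ is $1$-Lipschitz, $|g_0|\leqslant1$, and $T(g_0,u)\geqslant1/2$. The function $\xi$ takes values in $[0,1]$, is $\delta^{-1}$-Lipschitz, vanishes off $U$, and equals $1$ on $\{g_0\neq0\}$.

Fix a smooth function $\psi\geqslant0$ with compact support in $(-1,1)^k$ and integral $1$, and let $\psi_t(z)=t^{-k}\psi(z/t)$. By a \emph{test function} we mean a $1$-Lipschitz function $\phi:\Omega\to[-1,1]$. For $y\in\rr^k$ and $t>0$, define
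$$Z_\phi(y,t)=T\bigl(g_0\,\phi\,\psi_t(u-y),u\bigr),$$
$$W(y,t)=\{x\in U:|u(x)-y|<t\},\qquad\theta(y,t)=t^{-k}\mu(W(y,t)).$$
The function $Z_\phi$ is smooth. It is the value at $\phi$ of the slice over $y$, smoothed at scale $t$.

\begin{claim}\label{c1}
For every test function $\phi$, every $y\in\rr^k$, and every $\tau\leqslant t\leqslant1$,
$$|Z_\phi(y,t)|+|\partial_tZ_\phi(y,t)|+\sum_{i=1}^k|\partial_{y_i}Z_\phi(y,t)|\leqslant C\theta(y,t)^{1+\kappa}.$$
\end{claim}

\begin{proof}
If $W(y,t)$ is empty, then every term vanishes, so assume that it is not. Let $h=g_0\phi$, so that $\Lip(h)\leqslant2$. The function $t^kh\,\psi_t(u-y)$ is bounded by $C$, is $C/t$-Lipschitz, and vanishes off $W(y,t)$. The bound for $Z_\phi$ therefore follows from Lemma \ref{pieces}.

For a function $e$ on $\Omega$, let $u^{i,e}$ be the map obtained from $u$ by replacing its $i^{th}$ coordinate with $e$. Let $\zeta$ be smooth on $\rr^k$. Since $h\,\zeta(u)$ vanishes on $\partial\Omega$, the integral of $\det\nabla u^{i,h\zeta(u)}$ is zero. By the product and chain rules,
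$$\det\nabla u^{i,h\zeta(u)}=h\,(\partial_i\zeta)(u)\det\nabla u+\zeta(u)\det\nabla u^{i,h}$$
almost everywhere. Moreover, $\nabla h=0$ almost everywhere on $\{\xi\neq1\}$, because $h$ vanishes on that set. Hence
\begin{equation}\label{parts}
T\bigl(h\,(\partial_i\zeta)(u),u\bigr)=-T\bigl(\xi\,\zeta(u),u^{i,h}\bigr).
\end{equation}

Now let $\zeta_0(z)=\psi_t(z-y)$ and $\zeta_i(z)=t^{-1}(z_i-y_i)\psi_t(z-y)$ for $1\leqslant i\leqslant k$. Then
$$\partial_{y_i}[\psi_t(z-y)]=-\partial_i\zeta_0(z),\qquad\partial_t[\psi_t(z-y)]=-\sum_{i=1}^k\partial_i\zeta_i(z).$$
By \eqref{parts}, each derivative in the claim is a sum of at most $k$ terms of the form $T(\xi\,\zeta_l(u),u^{i,h})$. The function $t^k\xi\,\zeta_l(u)$ is bounded by $C$, is $C/t$-Lipschitz, and vanishes off $W(y,t)$, and the map $u^{i,h/2}$ is $1$-Lipschitz. Another application of Lemma \ref{pieces} proves the claim.
\end{proof}

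Let $\theta^*(y)=\sup_{t>0}\theta(y,t)$. This function is lower semicontinuous. We write $Z_1$ for $Z_\phi$ with $\phi=1$.

\begin{claim}\label{c2}
There is a constant $M$ such that, if $\eta$ is small enough, the compact set
$$E=\{y\in[-2,2]^k:\theta^*(y)\leqslant M,\ Z_1(y,\tau)\geqslant4^{-k}/8\}$$
satisfies $\vol(E)\geqslant c$.
\end{claim}

\begin{proof}
By Fubini's theorem,
$$\int_{\rr^k}Z_1(y,\tau)\,dy=T(g_0,u)\geqslant1/2\qquad\text{and}\qquad\int_{\rr^k}\theta(y,t)\,dy=2^k.$$
Since $\theta(y,t)^\kappa\leqslant t^{-k\kappa}=t^{-1/2}$, Claim \ref{c1} shows that for $\tau\leqslant t_0\leqslant1$,
$$\int_{\rr^k}|Z_1(y,\tau)-Z_1(y,t_0)|\,dy\leqslant C\int_\tau^{t_0}t^{-1/2}\,dt\leqslant Ct_0^{1/2}.$$
Fix a constant $t_0\leqslant 1$ for which the right side is at most $1/8$, and assume that $\eta$ is so small that $\tau\leqslant t_0$.

By Claim \ref{c1}, $|Z_1(y,t_0)|\leqslant Ct_0^{-k-1/2}$ for all $y$. The Hardy--Littlewood maximal inequality, applied to the image of $\mu$ under $u$, gives $\vol(\theta^*>M)\leqslant C/M$. We can therefore fix a constant $M$ such that the integral of $|Z_1(\cdot,t_0)|$ over $\{\theta^*>M\}$ is at most $1/8$. Then
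$$\int_{\{\theta^*\leqslant M\}}Z_1(y,\tau)\,dy\geqslant1/4.$$
Since $|u|\leqslant1$ on $U$, the function $Z_1(\cdot,\tau)$ vanishes off $[-2,2]^k$. Its integral over $E$ is thus at least $1/8$. On $E$ it is at most $CM^{1+\kappa}$ by Claim \ref{c1}, and the claim follows.
\end{proof}

\begin{claim}\label{c3}
For every test function $\phi$ and all $y,y'\in E$,
$$|Z_\phi(y,\tau)-Z_\phi(y',\tau)|\leqslant C(|y-y'|+\tau).$$
\end{claim}

\begin{proof}
Let $r=|y-y'|+\tau$. If $r>1$, it suffices to note that both terms are bounded by Claim \ref{c1}. If $r\leqslant1$, consider the polygonal path through $(y,\tau)$, $(y,r)$, $(y',r)$, and $(y',\tau)$. On its first and last segments, $\theta\leqslant M$. At a point $(y'',r)$ of the middle segment, $\theta(y'',r)\leqslant2^k\theta(y,2r)\leqslant2^kM$. Each segment has length at most $r$, so integrating the bounds of Claim \ref{c1} along the path gives the result.
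\end{proof}

\begin{claim}\label{c4}
For each $y\in E$ there exist points $x_j(y)\in W(y,\tau)$ and real numbers $\alpha_j(y)$, $j\in\nn$, such that
$$|\alpha_j(y)|\leqslant Cj^{-1-\kappa/2},\qquad\sum_{j=1}^\infty\alpha_j(y)\geqslant4^{-k}/8,$$
and for every test function $\phi$,
$$\Bigl|Z_\phi(y,\tau)-\sum_{j=1}^\infty\alpha_j(y)\phi(x_j(y))\Bigr|\leqslant C\tau.$$
\end{claim}

\begin{proof}
The set $W(y,\tau)$ is not empty, because $Z_1(y,\tau)\neq0$. Let $x_j=x_j(y)$ and $\chi_j$ be given by Lemma \ref{pieces} with $W=W(y,\tau)$, $t=\tau$, and $\theta=M$. The function $h=\tau^kg_0\psi_\tau(u-y)$ is bounded by $C$, is $C/\tau$-Lipschitz, and vanishes off $W$. Let $\alpha_j(y)=\tau^{-k}T(h\chi_j,u)$. By Lemma \ref{pieces}, $|\alpha_j(y)|\leqslant Cj^{-1-\kappa/2}$ and $\sum_j\alpha_j(y)=Z_1(y,\tau)$.

Given a test function $\phi$, let $\phi_j$ be the truncation of $\phi-\phi(x_j)$ to the interval $[-2\tau,2\tau]$. Then $\phi_j=\phi-\phi(x_j)$ on $\{\chi_j\neq0\}$. Applying the identity of Lemma \ref{pieces} to a multiple of $h\phi$, we find that
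$$Z_\phi(y,\tau)-\sum_{j=1}^\infty\alpha_j(y)\phi(x_j)=\tau^{-k}\sum_{j=1}^\infty T(h\phi_j\chi_j,u).$$
The function $h\phi_j/\tau$ is bounded by $C$, is $C/\tau$-Lipschitz, and vanishes off $W$. Hence $|T(h\phi_j\chi_j,u)|\leqslant C\tau^{k+1}j^{-1-\kappa/2}$, and we conclude by summing over $j$.
\end{proof}

We now let $\eta$ tend to $0$ along a sequence, and mark the objects belonging to the $n^{th}$ term with the index $n$. Then $\tau_n\to0$. After passing to a subsequence, the sets $E_n$ converge in the Hausdorff metric to a compact set $E_\infty\subset[-2,2]^k$. Every neighborhood of $E_\infty$ contains some $E_n$, so $\vol(E_\infty)\geqslant c$.

Fix a free ultrafilter $\mathcal{U}$ on $\nn$, and let $(X,d)$ be the ultraproduct of the spaces $(U_n,\varrho_n)$. Its points are the classes $[q_n]$ of sequences with $q_n\in U_n$, where $d([q_n],[q_n'])=\lim_{\mathcal{U}}\varrho_n(q_n,q_n')$ and sequences at distance zero are identified. This is a complete metric space, and $u_\infty([q_n])=\lim_{\mathcal{U}}u_n(q_n)$ defines a $1$-Lipschitz map $u_\infty:X\to\rr^k$.

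For each $y\in E_\infty$, choose $y_n\in E_n$ with $y_n\to y$, and define
$$x_j(y)=[x_{j,n}(y_n)],\qquad\alpha_j(y)=\lim_{\mathcal{U}}\alpha_{j,n}(y_n),\qquad z_y=\sum_{j=1}^\infty\alpha_j(y)\delta_{x_j(y)}.$$
The summable bound in Claim \ref{c4} does not depend on $n$. Thus $z_y$ is a finite signed measure, and we may exchange $\lim_{\mathcal{U}}$ with sums over $j$. In particular $z_y(X)\geqslant4^{-k}/8$, so $z_y\neq0$. Since $|u_n(x_{j,n}(y_n))-y_n|<\tau_n$, we have $u_\infty(x_j(y))=y$. If $q=[q_n]\in X$ and $0<r\leqslant1$, then $(r-\varrho_n(\cdot,q_n))_+$ is a test function on $\Omega_n$. Claims \ref{c3} and \ref{c4} therefore give, in the limit,
$$|z_y(\phi_{q,r})-z_{y'}(\phi_{q,r})|\leqslant C|y-y'|\qquad(y,y'\in E_\infty).$$
By Lemma \ref{atoms}, $\{X\}$ contains a $k$-flat.

Finally, Lemma \ref{extremal}$(c)$ gives
$$d([q_n],[q_n'])=\lim_{\mathcal{U}}\sigma_nd_{H_n}(\pi_n(q_n),\pi_n(q_n')),$$
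so $c_\hh(S)=1$ for every finite $S\subset X$. Hence $\hh$ contains a $k$-flat, and Theorem \ref{B} is proved.

\section{The quantities $D_n(\hh)$}

\begin{proof}[Proof of Theorem \ref{A}]
Suppose first that $\hh$ contains a $k$-flat for every $k$. By Theorem \ref{Dvo}, each finite subset of $\ell_2$ embeds with distortion arbitrarily close to $1$ into these flats. Thus $D_n(\hh)=1$ for all $n$.

Otherwise \eqref{saving} holds for some $k$, $K$, and $\beta$, with $p=k+1$. Given $n\geqslant2^k$, let $m=\lfloor n^{1/k}\rfloor-1$. Then $G_m$ has at most $n$ points, and its Euclidean metric is within a factor $\sqrt{k}$ of its $\ell_\infty$ metric. Hence $D_n(\hh)\geqslant m^\beta/(K\sqrt{k})$, which exceeds $n^{\beta/(2k)}$ when $n$ is large.
\end{proof}

\begin{rem}\upshape
The exponent in Theorem \ref{A} must depend on $\hh$, and every value in $(0,1)$ occurs. Hosts with such growth are due to Mendel and Naor (see \cite[Section 4]{Mendel}); here is a short verification. Fix $0<\beta<1$, let $s=1/(1-\beta)$, and let $\hh$ be the class of all spaces $(Y,d_Y^{1/s})$, where $d_Y$ is a metric. By the triangle inequality for $d_Y$, the set $\{1,\ldots,n\}\subset\rr$ requires distortion at least $(n-1)^\beta$. Conversely, given an $n$-point metric space $(S,d)$, let $d'(x,y)$ be the minimum of $\sum_id(x_{i-1},x_i)^s$ over all chains from $x$ to $y$. The minimum is attained by a chain with at most $n-1$ steps, so H\"older's inequality gives $(n-1)^{1-s}d^s\leqslant d'\leqslant d^s$. As $d'$ is a metric, $D_n(\hh)=(n-1)^\beta$ for $n\geqslant2$.
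\end{rem}

For a Banach space $Y$, define $D_n(\hh,Y)$ as we defined $D_n(\hh)$, with subsets of $Y$ in place of subsets of $\ell_2$. The next result shows that a dichotomy for $L_p$, $p\neq2$, cannot be polynomial. We do not consider here which slower rates hold for those spaces.

\begin{proposition}
A Banach space $Y$ is isomorphic to a Hilbert space, of finite or infinite dimension, if and only if for every class $\hh$ either $\sup_nD_n(\hh,Y)<\infty$, or there is $\beta>0$ such that $D_n(\hh,Y)\geqslant n^\beta$ for all large $n$.
\end{proposition}

\begin{proof}
The alternative is unchanged by an isomorphism of $Y$. For an infinite-dimensional Hilbert space it follows from Theorem \ref{A}. For $Y=\rr^k$, the first case holds if $\hh$ contains a $k$-flat, and otherwise the second follows from \eqref{saving}.

Conversely, suppose that the alternative holds for $\hh=\{\ell_2\}$. By Bourgain's theorem \cite{Bourgain}, every $n$-point metric space embeds into $\ell_2$ with distortion $O(\log n)$, so $D_n(\hh,Y)$ is bounded. Passing to an ultraproduct, we obtain a bi-Lipschitz embedding of $Y$ into a Hilbert space. A Banach space with such an embedding is isomorphic to a Hilbert space \cite[Chapter 7]{BL}.
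\end{proof}

Since $\hh$ is an arbitrary class, Theorem \ref{B} also has a finitary form. In the language of \cite{MNtrees}, Euclidean sets are locally rigid, and the number of points required is polynomial in the distortion.

\begin{corollary}
For every finite $S\subset\ell_2$ and $\ee>0$, there exist $k\in\nn$ and $\gamma>0$ with the following property. If $D\geqslant1$, $m\geqslant(2D)^\gamma$, and $f$ is an embedding of $\{0,\ldots,m\}^k$ into a metric space with distortion at most $D$, then $S$ embeds into the image of $f$ with distortion less than $1+\ee$.
\end{corollary}

\begin{proof}
We may assume that $S$ has at least two points. Let $\hh$ be the class of finite metric spaces into which $S$ does not embed with distortion less than $1+\ee$. Then $c_\hh(S)\geqslant1+\ee$, so by Theorem \ref{Dvo} there is $k$ such that $\hh$ contains no $k$-flat. If the image of $f$ belongs to $\hh$, then \eqref{saving} gives $m^\beta\leqslant KD$. This is incompatible with $m\geqslant(2D)^\gamma$ once $\gamma\beta\geqslant1$ and $2^{\gamma\beta}>K$.
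\end{proof}

Finally, \eqref{saving} requires only that opposite faces be kept apart. It therefore applies to maps which satisfy no quantitative lower bound.

\begin{corollary}
If $H$ is a metric space such that $\{H\}$ contains no $k$-flat, then there exists $0<\alpha<1$ such that no $\alpha$-H\"older map $f:[0,1]^k\to H$ is injective. In fact, the images of some two opposite faces under such a map must meet.
\end{corollary}

\begin{proof}
Let $K,\beta$ be as in \eqref{saving}, and choose $\alpha\in(0,1)$ with $\alpha>1-\beta$. Suppose that $f$ is $\alpha$-H\"older with constant $L$, and let $w$ be the least distance between the images of two opposite faces. The map $x\mapsto f(x/m)$ on $G_m$ has Lipschitz constant at most $Lm^{-\alpha}$. Hence $w\leqslant KLm^{1-\beta-\alpha}$ for all $m$, and $w=0$. Since the images of the faces are compact, two opposite ones meet.
\end{proof}

\end{document}
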